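\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{oss}{Remark}
\newtheorem{defi}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\allowdisplaybreaks

\title{The Secret Key Capacity of a Source\\ Has No Single-Letter Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study secret key agreement between two terminals that observe a memoryless source and talk in public, while an eavesdropper holds correlated observations. We prove that the capacity is not given by any formula with finitely many auxiliary variables of bounded cardinality, and that, on fixed alphabets, it is undecidable whether it equals two bits. We also prove that the capacity is not additive and that the Gohari--Anantharam upper bound is not tight. The main tool is a converse which turns any protocol attaining the mutual information into a strong coordination scheme for two terminals with independent inputs.
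\end{abstract}

\section{Introduction}
Two devices that measure the same physical phenomenon can turn their measurements into a cryptographic key, even if all their messages are overheard and an adversary takes measurements of its own. The largest key rate is the secret key capacity of the source, introduced in 1993 by Maurer \cite{maurer} and by Ahlswede and Csisz\'ar \cite{ac}.

Two regimes have to be distinguished. For \emph{one-way} discussion the capacity has a single-letter formula \cite{ac}. For \emph{two-way} discussion, finding such a formula is a long-standing problem of information-theoretic security; see the survey \cite{stw}. The intrinsic information bound \cite{mw} was improved by Renner and Wolf \cite{rw} and then by Gohari and Anantharam \cite{ga}, whose upper bound is, to our knowledge, the best available. The lower bound of \cite{ga} is known to be loose \cite{ggk}. Abin and Gohari \cite{ag} conjectured that the upper bound is loose as well, and proposed a candidate source. Prettico and Ac\'in \cite{pa} gave evidence, but no proof, that the capacity is not additive.

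Our approach has a parallel in strong coordination \cite{cpc}. Cervia, Luzzi, Le Treust and Bloch \cite{cllb} require the transmitted signals to be coordinated together with the source and the actions. They compare two joint distributions built from the same kernels, following \cite{yag}, and they single-letterize a nearly i.i.d.\ block with an auxiliary variable made of the common randomness and of other letters of the block. We study the public signals of a key agreement protocol. If the key rate is $I(X;Y)$, we find a block that is nearly i.i.d.\ given the signals and a few revealed letters. We then show that two terminals holding one \emph{independent} letter each can reproduce the joint distribution of the signals with either letter.

This condition retains the order in which the terminals speak, and it is rigid enough to make them count. In this paper we use it to encode Diophantine inequalities in the capacity, which answers the single-letter question in the negative. A related construction shows that the capacity is not additive and can lie strictly below the bound of \cite{ga}.

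Section \ref{sec:prel} collects the tools, and Section \ref{sec:model} gives the model and the results. Sections \ref{sec:in} and \ref{sec:out} prove the inner and the outer bound of the first theorem. Section \ref{sec:add} proves non-additivity.

\section{Preliminaries}\label{sec:prel}
Alphabets are finite, logarithms are binary, and $\N=\{0,1,\dots\}$. We write $\mathbb D$ for relative entropy, $X_i^j=(X_i,\dots,X_j)$, $X^j=X_1^j$, and $q[\tau]$ for the mean of a function $\tau$ under a distribution $q$.

We use the two standard properties of random binning \cite[Ch.~13 and 17]{ck}.

\begin{lem}[Random binning]\label{lem:bin}
Let $(A^n,B^n)$ be i.i.d.

(i) If $\rho>H(A|B)$, then $A^n$ can be recovered with vanishing error probability from $B^n$ and a bin index of rate $\rho$.

(ii) If $M$ takes at most $2^{n\rho}$ values and $R+\rho<H(A|B)$, there is a bin index $L$ of $A^n$, of rate $R$, with $H(L)=nR-o(n)$ and $I(L;B^n,M)=o(n)$.
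\end{lem}

A \emph{conversation} on inputs $(A,B)$ is a finite sequence $F=(F_0,\dots,F_r)$. The public coin $F_0$ is independent of the inputs. For odd $j$, Alice draws $F_j$ from a kernel given $(A,F_{<j})$, and for even $j\ge2$, Bob draws it given $(B,F_{<j})$. Private randomness can be absorbed in these kernels, because its conditional distribution given the inputs and the messages does not depend on the other terminal's input.

For arbitrary random variables $A,B,\Pi$ and $F=(F_0,\dots,F_r)$, define, with sums over $j\geq1$,
\begin{align*}
\Lambda(A,B|\Pi)&=\textstyle\sum_{j\text{ odd}}I(F_j;B|F_{<j},\Pi)\\
&\quad+\textstyle\sum_{j\text{ even}}I(F_j;A|F_{<j},\Pi),\\
\Delta(A,B|\Pi)&=\textstyle\sum_{j\text{ odd}}I(F_j;B|A,F_{<j},\Pi)\\
&\quad+\textstyle\sum_{j\text{ even}}I(F_j;A|B,F_{<j},\Pi).
\end{align*}

\begin{lem}\label{lem:coord}
(i) We have
\[
I(A;B|F,\Pi)-I(A;B|F_0,\Pi)=(\Delta-\Lambda)(A,B|\Pi).
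\]
(ii) Let $(F_0,\Pi)$ be independent of $(A,B)$. There is a conversation with public coin $(F_0,\Pi)$, on independent inputs distributed as $A$ and $B$, whose joint distribution $\bar P$ satisfies
\[
\mathbb D\big(P_{F\Pi}P_{A|F\Pi}P_{B|F\Pi}\,\big\|\,\bar P\big)=\Lambda(A,B|\Pi).
\]
\end{lem}

Now let the inputs $U\sim\mu$ and $V\sim\nu$ be independent. Let $\mathcal H$ be the affine space of pairs $(a,b)\in\R^{\mathcal U}\times\R^{\mathcal V}$ with $\sum_ua_u=\sum_vb_v=1$, and let $\mathcal S\subset\mathcal H$ be the set of nonnegative pairs. After each message the posterior of $(U,V)$ is a product $a\otimes b$, and we call $(a,b)\in\mathcal S$ the \emph{state}. The state is a martingale, and each message changes only one of its two components. Hence the final state satisfies
\begin{equation}\label{eq:jensen}
\Psi(\mu,\nu)\le\E\,\Psi(a,b)
\end{equation}
for every $\Psi$ that is convex in $a$ and in $b$ separately \cite{ah}.

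We say that $(\mu,\nu)$ \emph{reaches} a closed set $\mathcal T\subset\mathcal S$ if conversations can make the expected distance from the final state to $\mathcal T$ arbitrarily small. An \emph{axis line} is a line of $\mathcal H$ on which $a$ or $b$ is constant.

\begin{lem}\label{lem:cert}
Let $\mathcal N\subset\mathcal H$ be the zero set of a vector-valued bilinear map $\gamma$. Let $\Psi:\mathcal H\to\R$ be smooth, and affine on every axis line contained in $\mathcal N$. If $(\mu,\nu)$ reaches $\mathcal T\subset\mathcal N\cap\mathcal S$, then $\Psi(\mu,\nu)\le\max_{\mathcal T}\Psi$.
\end{lem}

Lemmas \ref{lem:coord} and \ref{lem:cert} are proved in the Appendix.

\section{System model and main results}\label{sec:model}
Alice, Bob and Eve observe $X^n$, $Y^n$ and $Z^n$, drawn i.i.d.\ from a source $P=P_{XYZ}$. Alice and Bob hold a conversation $F$ on $(X^n,Y^n)$, with any number of rounds. Alice then generates $L\in\mathcal L_n$ from $(X^n,F)$, and Bob generates $L'\in\mathcal L_n$ from $(Y^n,F)$.

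\begin{defi}
A rate $R$ is \emph{achievable} if there are protocols with $\mathbb P\{L\ne L'\}\to0$ and $I(L;Z^n,F)=o(n)$, for which $H(L)$ and $\log|\mathcal L_n|$ are both $nR+o(n)$. The \emph{secret key capacity} $C(P)$ is the largest achievable rate.
\end{defi}

Strong secrecy gives the same capacity \cite{mw2}. We always have $C(P)\le I(X;Y)$, with equality if $Z$ is constant \cite{maurer,ac}. The bound of \cite{ga} is $C(P)\le C_{\rm GA}(P)$, where
\[
C_{\rm GA}(P)=\inf_J\big\{I(X;Y|J)+\Theta(J)\big\}.
\]
Here $J$ is jointly distributed with $(X,Y,Z)$, and $\Theta(J)$ is the maximum of $I(V;J|U)-I(V;Z|U)$ over the Markov chains $U-V-(X,Y)-(J,Z)$.

\begin{defi}\label{def:formula}
A function of $P$, on fixed alphabets, has a \emph{finite-letter formula} if its graph can be defined by a finite formula made of real constants and variables, $+$, $\times$, $\exp$, $=$, $<$, Boolean connectives and quantifiers over the reals.
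\end{defi}

This covers every expression with finitely many suprema and infima over auxiliary variables of bounded cardinality, whose objective and constraints involve entropies and Markov chains on a fixed number of copies of the source.

Fix $d\ge1$ and $D\ge3$. Let $\mathcal P$ be the space of real polynomials in $d$ variables with degree at most $D$ in each. Let $e_1,\dots,e_d$ be the unit vectors, $c=1/(2d)$, and
\[
\Sigma h(t)=\sum_{j=1}^dh(t+e_j),\qquad \hat h=\sum_{k\ge0}(c\Sigma)^kh.
\]
The operator $\Sigma-d\,\mathrm{Id}$ is nilpotent on $\mathcal P$. So the series converges, and $h\mapsto\hat h=(\mathrm{Id}-c\Sigma)^{-1}h$ is a linear bijection with a rational matrix. Call $Q\in\mathcal P$ \emph{admissible} if $\hat Q(0)\ge0$. Every $Q$ that is nonnegative on $\N^d$ is admissible.

\begin{teo}\label{teo:main}
For every admissible $Q$ there is an explicit source $P_Q$ with $I(X;Y)=2$ such that
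\[
C(P_Q)=2\iff Q(t)\ge0\ \text{ for all }t\in\N^d.
\]
Its alphabets depend only on $(d,D)$. Its probabilities are rational functions, over $\mathbb Q$, of the coefficients of $Q$.
\end{teo}

\begin{cor}\label{cor}
(i) There are fixed alphabets on which the secret key capacity has no finite-letter formula.

(ii) There are fixed alphabets on which no algorithm decides, given a rational source $P$, whether $C(P)=2$.
\end{cor}

\begin{IEEEproof}
(i) Take $d=1$, $D=3$ and $Q_\theta(t)=(t-\theta)^2-\frac19$ with $\theta\in\R$. Then $\hat Q_\theta(0)=2[(\theta-1)^2+\frac{17}9]>0$, and
\[
C(P_{Q_\theta})=2\iff\operatorname{dist}(\theta,\N)\ge1/3.
\]
This set of parameters has infinitely many connected components. By Wilkie's theorem \cite{wilkie}, every subset of $\R$ defined by a formula as in Definition \ref{def:formula} is a finite union of points and intervals.

(ii) There is an integer polynomial $g(m,t)$ such that no algorithm decides, given $m\in\N$, whether $g(m,\cdot)$ has a zero in $\N^d$ \cite{mat}. Put $Q=g(m,\cdot)^2-1$. If $\hat Q(0)<0$, there is a zero. Otherwise there is a zero exactly when $C(P_Q)\neq2$.
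\end{IEEEproof}

\begin{teo}\label{teo:add}
There are sources $P$ and $P'$, where Eve's observation in $P'$ is constant, such that
\[
C(P\otimes P')>C(P)+C(P')\quad\text{and}\quad C(P)<C_{\rm GA}(P).
\]
\end{teo}

\begin{oss}
Definition \ref{def:formula} does not cover auxiliary variables of unbounded size, such as $J$. Theorem \ref{teo:add}, however, rules out every subadditive expression. We do not show that $C$ is hard to approximate, and we do not decide the particular source proposed in \cite{ag}.
\end{oss}

\begin{oss}
K\"orner \cite{korner} asked what single-letterization should mean, and logical obstructions are known for channels with memory \cite{agarwal} and for network coding \cite{li}. Describing conversations by separately convex functions goes back to Aumann and Hart \cite{ah}; see \cite{mi,bkmn} for its use in interactive and secure computation.
\end{oss}

\section{Proof of Theorem \ref{teo:main}: inner bound}\label{sec:in}
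We first build the source, and then a protocol of rate $2$ for the case where $Q\ge0$ on $\N^d$.

\subsection{Target sets}
Let $\mathcal V$ be the set of monomials in $\mathcal P$, let $\mathcal U=\mathcal V\cup\{*\}$, and write $Q=\sum_vQ_v\,v$. The polynomials $\hat v$ form a basis of $\mathcal P$. We regard $a\in\R^{\mathcal U}$ and $b\in\R^{\mathcal V}$ as the linear functionals on $\mathcal P$ with
\[
a[\hat v]=a_v,\qquad b[\hat v]=b_v\qquad(v\in\mathcal V).
\]
Conversely, a functional $a$ becomes a vector of $\R^{\mathcal U}$ on setting $a_*=a[\hat Q]$. The product $a\otimes b$ acts on polynomials in $(s,t)\in\R^d\times\R^d$.

Let $\delta_t$ be evaluation at $t$. Let $\mu$ and $\nu$ be the vectors of $\delta_0$ in $\R^{\mathcal U}$ and $\R^{\mathcal V}$, scaled to sum to one. They are nonnegative because $Q$ is admissible.

Define $\mathcal N\subset\mathcal H$ by the bilinear equations
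\begin{align}
\textstyle(a_*-\sum_vQ_va_v)\sum_vb_v&=0,\label{eq:n0}\\
(a\otimes b)\big[g(s)h(t)(s_j-t_j)(s_j-t_j-1)\big]&=0,\label{eq:n1}
\end{align}
for every $j$ and all monomials $g,h\in\mathcal P$ of degree at most $D-2$ in the $j$th variable.

For $e\in\{0,1\}^d$, let $\chi_e$ be the multilinear polynomial in $s-t$ that equals $1$ at $e$ and $0$ on the rest of $\{0,1\}^d$. We define $d+1$ subsets of $\mathcal N\cap\mathcal S$:
\begin{itemize}
\item in $\mathcal T_0$, the functional $a\otimes b$ annihilates every $\chi_e$ with $e$ of weight at least two, and every $(\chi_{e_j}+c\chi_0)h$ with $1\le j\le d$ and $h\in\{1,t_1,\dots,t_d\}$;
\item in $\mathcal T_j$, $1\le j\le d$, it annihilates every $\chi_e$ with $e\notin\{0,e_j\}$, and every $(\chi_0+c\chi_{e_j})g$ with $g\in\{1,s_1,\dots,s_d\}$.
\end{itemize}
Put $\mathcal T=\bigcup_{j=0}^d\mathcal T_j$ and
\[
A_t=\delta_t-c\sum_{j=1}^d\delta_{t+e_j},\qquad B_{t,j}=\delta_t-c\,\delta_{t+e_j}.
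\]
The pair $(A_t,\delta_t)$ satisfies the bilinear equations of $\mathcal T_0$, and $(\delta_{t+e_j},B_{t,j})$ satisfies those of $\mathcal T_j$. Moreover,
\begin{equation}\label{eq:At}
A_t[\hat h]=h(t)\qquad(h\in\mathcal P).
\end{equation}

List the equations of $\mathcal T_j$, including \eqref{eq:n0} and \eqref{eq:n1}, as
\[
\textstyle\sum_{u,v}a_ub_v\,\gamma(u,v)=0,\qquad\gamma\in\mathcal G_j.
\]
We divide each $\gamma$ by one plus the sum of its squared entries, so that $|\gamma|\le1$.

\subsection{The source}
Take independent $U\sim\mu$ and $V\sim\nu$, uniform bits $K$ and $M$, and uniform binary strings $R$ and $R'$ indexed by $0,\dots,d$. With inner products modulo two, set
\[
X=(K,U,R,M),\qquad Y=(K,V,R',M\oplus\langle R,R'\rangle).
\]
The first and last entries of $Y$ are uniform bits, independent of each other and of $(V,R')$, and they are determined by $(X,V,R')$. Thus $I(X;Y)=2$.

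The following functions of $(U,R,V,R')$ are called \emph{tests}:
\begin{enumerate}
\item[T1.] $(-1)^{R_0+\dots+R_d}$;
\item[T2.] $(-1)^{\langle x,R'\rangle}$, for each string $x$ of weight at least two;
\item[T3.] $(-1)^{R'_j}\gamma(U,V)$, for $0\le j\le d$ and $\gamma\in\mathcal G_j$.
\end{enumerate}
With probability $1/2$, Eve observes $Z=(U,R,V,R')$. Otherwise she observes the index of a uniformly chosen test $\tau$, together with a random sign of mean $K\tau(U,R,V,R')$. This defines $P_Q$.

Informally, the terminals must exchange information to agree on the second bit. Any test that becomes biased in the process leaks the first bit.

\subsection{Conversation on one letter}
Assume $Q\ge0$ on $\N^d$. For $t\in\N^d$, the vectors $\delta_t$ and $A_t$ are nonnegative, by the definition of $\hat h$ and by \eqref{eq:At}. So is $B_{t,j}=A_t+c\sum_{l\ne j}\delta_{t+e_l}$.

We track unnormalized states. A terminal realizes a decomposition $a=\sum_ia^{(i)}$ into nonnegative vectors by sending $i$ with probability $a^{(i)}_u/a_u$ on input $u$. The conversation starts at $t=0$. From a multiple of $(\delta_t,\delta_t)$, one stage runs as follows:
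\begin{itemize}
\item Alice uses $\delta_t=A_t+c\sum_j\delta_{t+e_j}$. If the first term is selected, they stop in $\mathcal T_0$.
\item If term $j$ is selected, Bob uses $\delta_t=B_{t,j}+c\,\delta_{t+e_j}$. They either stop in $\mathcal T_j$ or continue from $t+e_j$.
\end{itemize}
The entries of $\delta_t$ grow polynomially in $t$. Hence the probability $\varepsilon_k$ of not stopping within $k$ stages is at most $(dc^2)^k$ times a polynomial in $k$, and it tends to zero.

After a stop in $\mathcal T_j$, Alice announces $(R_l)_{l\ne j}$ and Bob announces $R'_j$. Both can now compute
\[
S=(K,\ M\oplus R_jR'_j).
\]
Given the messages, every test has mean zero. For T1, T2, and T3 with index other than $j$, this is because the test involves an unannounced uniform bit. For T3 with index $j$, it is because the state lies in $\mathcal T_j$. Since $M$ influences neither $Z$ nor the messages, $S$ is uniform given both. If they have not stopped after $k$ stages, they set $S=(0,0)$.

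\subsection{Random binning}
The terminals run this conversation on each letter. They obtain a common i.i.d.\ sequence $S^n$ whose entropy given Eve's view is $2(1-\varepsilon_k)$ per letter. By Lemma \ref{lem:bin}(ii), $C(P_Q)\ge2(1-\varepsilon_k)$ for every $k$. Hence $C(P_Q)=2$. \hfill\IEEEQED

\section{Proof of Theorem \ref{teo:main}: outer bound}\label{sec:out}

\subsection{From key agreement to strong coordination}
The following necessary condition holds for every source.

\begin{prop}\label{prop}
If $C(P)=I(X;Y)$, there are random distributions $q$ and $q'$ on $\mathcal X\times\mathcal Y$, with $\E q=P_{XY}$ and $\E[q'|q]=q$, such that:
\begin{enumerate}
\item[(a)] $q'$ is almost surely a product distribution;
\item[(b)] $q$ and $q'$ almost surely induce the same distribution of $Z$ through $P_{Z|XY}$;
\item[(c)] $(q_X,q_Y)$ is a limit in law of final states of conversations on independent inputs with distributions $P_X$ and $P_Y$.
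\end{enumerate}
\end{prop}

Property (a) reflects Tyagi's observation \cite{tyagi} that an optimal key and the transcript make the sources nearly independent. Revealing a few letters to decouple the others is the wringing, or pinning, technique \cite{ahlswede,rt}. Rebuilding a protocol round by round from conditional distributions also appears in direct product theorems \cite{brwy}.

\begin{IEEEproof}
Take protocols of rate $I(X;Y)$. Add to $F_0$ a uniform permutation of the indices, which both terminals apply before they start. All entropies conditioned on $F_0$ are then invariant under permutations of the source letters. We refer to this as symmetry.

Since $\Delta(X^n,Y^n)=0$, Lemma \ref{lem:coord}(i) and the Markov chain $L-(X^n,F)-Y^n$ give
\begin{align*}
nI(X;Y)&=\Lambda(X^n,Y^n)+I(L;Y^n|F)\\
&\quad+I(X^n;Y^n|F,L).
\end{align*}
By secrecy and Fano's inequality, the middle term is at least $nI(X;Y)-o(n)$. So there is a positive integer $\ell=o(n)$ such that
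\begin{equation}\label{eq:small}
\Lambda(X^n,Y^n),\ I(X^n;Y^n|F,L),\ I(L;Z^n|F)\le\ell.
\end{equation}

\emph{A nearly i.i.d.\ block.} Put $W_i=(X_i,Y_i,Z_i)$ and $\sigma=\log|\mathcal X\times\mathcal Y\times\mathcal Z|$. Fix an integer $N$, let $\varepsilon=(2\sigma+1)/N$, and take $n$ with $(2N+1)^N\ell<n$. The function
\[
m\mapsto H(W_n|F,W^m)+H(W_n|F,L,W^m)
\]
is nonincreasing, with values in $[0,2\sigma]$. Hence, for some $m=(2N+1)^j\ell$ with $0\le j<N$, it drops by at most $\varepsilon$ between $m$ and $m+2k$, where $k=Nm$. Note that
\begin{equation}\label{eq:budget}
\ell+m\sigma\le k\varepsilon.
\end{equation}
For $G=(F,W^m)$ and for $G=(F,L,W^m)$, we thus have
\begin{equation}\label{eq:stable}
I(W_n;W^{m+2k}|G)\le\varepsilon.
\end{equation}
By symmetry, $I(W_i;W^{i-1}|G)\le\varepsilon$ for $m<i\le m+2k$. Split these indices into two consecutive blocks $\mathcal B$ and $\mathcal B'$ of size $k$. The chain rule gives
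\begin{gather}
I(W_{\mathcal B};W_{\mathcal B'}|G)\le k\varepsilon,\label{eq:blocks}\\
H(A_n|G)-\varepsilon\le\tfrac1kH(A_{\mathcal B}|G)\le H(A_n|G),\label{eq:iid}
\end{gather}
whenever $A_i$ is a fixed function of $W_i$.

Conditioning on $W^m$ changes a mutual information by at most $m\sigma$. By \eqref{eq:small} and \eqref{eq:budget}, both $I(L;Z_{\mathcal B}|F,W^m)$ and $I(X_{\mathcal B};Y_{\mathcal B}|F,L,W^m)$ are therefore at most $k\varepsilon$. With \eqref{eq:iid}, this yields
\begin{equation}\label{eq:ab}
\begin{split}
I(L;Z_n|F,W^m)&\le2\varepsilon,\\
I(X_n;Y_n|F,L,W^m)&\le3\varepsilon.
\end{split}
\end{equation}

\emph{Coordination of the signals.} We still have $\Delta(X^n,Y^n|W^m)=0$. So Lemma \ref{lem:coord}(i) gives
\begin{align}
\Lambda(X^n,Y^n|W^m)&\le nI(X;Y)-I(X^n;Y^n|F)+m\sigma\nonumber\\
&\le k\varepsilon.\label{eq:loss}
\end{align}
For $0\le s,t<k$, let
\[
\Pi_{s,t}=(W^m,\,X_{m+1}^{m+s},\,Y_{m+k+1}^{m+k+t}).
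\]
For each $s$,
\begin{align*}
&\sum_{t=0}^{k-1}\sum_{j\text{ odd}}I(F_j;Y_n|F_{<j},\Pi_{s,t})\\
&\overset{(i)}{=}\sum_{j\text{ odd}}I(F_j;Y_{\mathcal B'}|X_{m+1}^{m+s},F_{<j},W^m)\\
&\overset{(ii)}{\le}I(X_{m+1}^{m+s};Y_{\mathcal B'}|F,W^m)+\Lambda(X^n,Y^n|W^m)
\overset{(iii)}{\le}2k\varepsilon.
\end{align*}
Here $(i)$ is symmetry and the chain rule. Step $(ii)$ is Lemma \ref{lem:coord}(i) for the pair $(X_{m+1}^{m+s},Y_{\mathcal B'})$, together with the monotonicity of $\Lambda$ in its two arguments. Step $(iii)$ is \eqref{eq:blocks} and \eqref{eq:loss}.

In the same way, for each $t$, the sum of $I(F_j;X_n|F_{<j},\Pi_{s,t})$ over $s$ and even $j$ is at most $2k\varepsilon$. Averaging over $(s,t)$, we find $\Pi=\Pi_{s,t}$ with
\begin{equation}\label{eq:c}
\Lambda(X_n,Y_n|\Pi)\le4\varepsilon.
\end{equation}
By \eqref{eq:stable}, replacing $W^m$ with $\Pi$ raises each bound in \eqref{eq:ab} by at most $\varepsilon$.

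\emph{Passing to the limit.} Consider the random distributions $P_{X_nY_n|F\Pi}$ and $P_{X_nY_n|F\Pi L}$. Let $N\to\infty$ along a subsequence on which they converge jointly in law, to $(q,q')$. The relations $\E q=P_{XY}$ and $\E[q'|q]=q$ are preserved. The bounds \eqref{eq:ab}, with $\Pi$ in place of $W^m$, give (a) and (b), because $(F,\Pi,L)-(X_n,Y_n)-Z_n$ is a Markov chain.

Finally, $(F_0,\Pi)$ is independent of $(X_n,Y_n)$. By \eqref{eq:c}, Lemma \ref{lem:coord}(ii) and Pinsker's inequality, a conversation on independent inputs reproduces $P_{F\Pi}P_{X_n|F\Pi}P_{Y_n|F\Pi}$ within total variation $O(\sqrt\varepsilon)$. Its posteriors are then within $O(\sqrt\varepsilon)$ of $P_{X_n|F\Pi}$ and $P_{Y_n|F\Pi}$ on average. This gives (c).
\end{IEEEproof}

\subsection{The target must be reached}\label{sec:reach}
Assume $C(P_Q)=2$, and take $(q,q')$ from Proposition \ref{prop}. The statements below hold almost surely.

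The final state of a conversation on independent inputs satisfies $\E[a\otimes b]=P_X\otimes P_Y$. The bit $K$ belongs to both $X$ and $Y$, so (c) gives $\E\,(q[K])^2=1/4$. As $\E\,q[K]=1/2$, it follows that $q[K]=1/2$. By (a), $K$ is constant under $q'$. Given $q$, each of its two values therefore occurs with probability $1/2$.

By (b), $q$ and $q'$ have the same marginal on $(U,R,V,R')$, and $q'[K\tau]=q[K\tau]$ for every test $\tau$. The outcomes $q'$ with $K=0$ show that $q[K\tau]=0$. Now take an outcome $q'$ with $K=1$. All tests have mean zero under it.

By T1, the support of $q'_X$ contains two points with different strings $R$. Let $x\ne0$ be their difference. Both points are compatible with every point in the support of $q'_Y$, so $\langle x,R'\rangle$ is constant under $q'$. By T2, $x$ has weight one, so some $R'_j$ is constant. By T3 and (a), $(q'_U,q'_V)\in\mathcal T_j$.

Thus $(q_U,q_V)\in\mathcal T$. In the conversations of (c), we regard the components other than $U$ and $V$ as private randomness. We conclude that $(\mu,\nu)$ reaches $\mathcal T$.

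\subsection{A negative value of $Q$ is an obstruction}
Call $(a,b)\in\mathcal N$ \emph{atomic} if $a=\sum_s\alpha_s\delta_s$ and $b=\sum_t\beta_t\delta_t$ are finite sums over points of $\R^d$, with nonzero coefficients, and $s-t\in\{0,1\}^d$ for all atoms $s$ and $t$.

In each coordinate, one of the two sets of atoms then takes a single value, and the other at most two. So the representation is unique, because evaluations on a grid with four values per coordinate are linearly independent on $\mathcal P$. Also, an atom $(s,t)$ of $a\otimes b$ is determined by $e=s-t$, and its weight is
\[
w_e=(a\otimes b)[\chi_e].
\]
The next lemma is proved in the Appendix.

\begin{lem}\label{lem:smooth}
Let $\psi:\R^d\times\R^d\to\R$ be smooth with compact support. There is a smooth $\Psi:\mathcal H\to\R$ that equals $\sum_{s,t}\alpha_s\beta_t\psi(s,t)$ at atomic pairs and vanishes on the rest of $\mathcal N$. It is affine on every axis line contained in $\mathcal N$.
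\end{lem}

Consider an atomic pair in $\mathcal T_0$. The equations of $\mathcal T_0$ say that $w_{e_j}=-cw_0$ for all $j$, that the other weights vanish, and that all atoms have the same $t$. Hence
\[
a\otimes b=w_0\,A_t\otimes\delta_t,\qquad w_0\ne0.
\]
Let $1\in\mathcal V$ be the constant monomial, so that $\hat1=2$. By \eqref{eq:At}, $a_1b_1=2w_0$ and $a_*b_1=2w_0Q(t)$. Both are nonnegative, so
\begin{equation}\label{eq:sign}
w_0>0\quad\text{and}\quad Q(t)\ge0.
\end{equation}
Similarly, for an atomic pair in $\mathcal T_j$ with $j\ge1$, the product $a\otimes b$ is a multiple of some $\delta_{t+e_j}\otimes B_{t,j}$.

Suppose that $Q(t^*)<0$ for some $t^*\in\N^d$. Choose a path $0=t^0,\dots,t^k=t^*$ with steps in $\{e_1,\dots,e_d\}$. Choose a smooth $\kappa\ge0$ with compact support and $\kappa(0)=1$, such that $\kappa(t-t^*)=0$ whenever $Q(t)\ge0$. Put
\[
\phi(t)=\sum_{i=0}^kc^{2(k-i)}\kappa(t-t^i).
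\]
For $i\ge1$, applying $c^2\Sigma$ to term $i$ produces term $i-1$ plus nonnegative terms. Therefore
\begin{equation}\label{eq:phi}
\phi(t)-c^2\Sigma\phi(t)\le\kappa(t-t^*).
\end{equation}
Apply Lemma \ref{lem:smooth} to $\psi(s,t)=\phi(s)\zeta(s-t)$, where $\zeta$ is smooth with compact support, $\zeta(0)=1$ and $\zeta(e_j)=c$. Then:
\begin{itemize}
\item at atomic pairs of $\mathcal T_0$, $\Psi=w_0(\phi(t)-c^2\Sigma\phi(t))\le0$, by \eqref{eq:sign} and \eqref{eq:phi};
\item at atomic pairs of $\mathcal T_j$, $j\ge1$, $\Psi$ is a multiple of $c\,\phi(t+e_j)-c\,\phi(t+e_j)=0$;
\item at all other points of $\mathcal T$, $\Psi=0$.
\end{itemize}
But $\Psi(\mu,\nu)$ is a positive multiple of $\phi(0)>0$. By Lemma \ref{lem:cert}, $(\mu,\nu)$ does not reach $\mathcal T$. By Section \ref{sec:reach}, $C(P_Q)<2$. \hfill\IEEEQED

\section{Proof of Theorem \ref{teo:add}}\label{sec:add}

\subsection{The two sources}
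Partition $\mathbb Z_3^2$ into the cell $\{(1,1)\}$ and the four cells
\begin{gather*}
\{0\}\times\{0,1\},\qquad\{0,1\}\times\{2\},\\
\{2\}\times\{1,2\},\qquad\{1,2\}\times\{0\}.
\end{gather*}
Label the cells by $\pi:\mathbb Z_3^2\to\mathbb Z_5$. This is the classical example of a function that cannot be computed privately \cite{kush}, even approximately \cite{mpr}. Let $f$ be the indicator of $(1,1)$.

For the source $P$, take independent uniform $U,V\in\mathbb Z_3$, uniform bits $K,M$, and a bit $E$ of mean $\eta\in(0,1/2]$. Set
\[
X=(K,U,M),\qquad Y=\big(K,V,E,E\cdot(M\oplus f(U,V))\big).
\]
Then $I(X;Y)=1+\eta$. There are seven tests. Four are the differences of the indicators of the two points in a two-point cell. The other three are $(E-\eta)\mathbf 1\{V=v\}$, for $v\in\mathbb Z_3$. Eve observes the index of a uniform test $\tau$ and a sign of mean $K\tau$. Note that $Z$ is uniform given $(K,M,\pi(U,V))$.

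The source $P'$ is a one-time truth table \cite{ikmop}. Take independent uniform $R,R'\in\mathbb Z_3$ and a uniform table $A:\mathbb Z_3^2\to\mathbb Z_5$. Put $B(i,j)=A(i,j)-\pi(i-R,j-R')$. Alice observes $X'=(R,A)$, Bob observes $Y'=(R',B)$, and Eve observes nothing. Thus $C(P')=I(X';Y')=9\log5$.

\subsection{Inner bound for the product}
Write $N=\pi(U,V)$. On each letter the terminals announce $O=(U+R,V+R')$, which is independent of $(X,Y,Z)$. Then $A(O)-B(O)=N$. They apply Lemma \ref{lem:bin}(i) three times:
\begin{itemize}
\item Alice bins $A(O)$ at rate $H(N|V)$, and Bob recovers $N$;
\item Bob bins $N$ at rate $H(N|U)$, and Alice recovers it;
\item Alice bins $M$ at rate $1-\eta$, and Bob, who now knows $f(U,V)$, recovers it.
\end{itemize}
Since $I(U;V)=I(U;V|N)=0$, we have $H(N|U)+H(N|V)=H(N)$. The total rate is thus arbitrarily close to $H(N)+1-\eta$.

Every cell determines $U$ or $V$. If it determines $U$, Bob knows $R$ and can compute $A$, and we put $T=A$. Otherwise Alice can compute $B$, and we put $T=B$. The common variable $(K,M,N,T)$ has entropy $2+H(N)+9\log5$ and is independent of $(Z,O)$. By Lemma \ref{lem:bin}(ii),
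\begin{equation}\label{eq:product}
C(P\otimes P')\ge1+\eta+C(P').
\end{equation}

\subsection{Outer bound for $P$}
At the state $(a,b)$, the first four tests have means
\[
\gamma=\big(a_0(b_0-b_1),\,b_2(a_0-a_1),\,a_2(b_1-b_2),\,b_0(a_1-a_2)\big).
\]
The only zero of $\gamma$ in the interior of $\mathcal S$ is the uniform pair. Apply Lemma \ref{lem:cert} to a smooth bump supported in the interior and positive at that pair. It shows that the uniform pair does not reach the set of boundary zeros of $\gamma$.

Let $\omega(\cdot)$ be the smallest entry of a distribution on $\mathbb Z_3^2$. By compactness, there is a constant $c_0>0$ such that every conversation on independent uniform $U,V$ satisfies
\begin{equation}\label{eq:stuck}
\E\big[\|\gamma(a,b)\|_1+\omega(a\otimes b)\big]\ge c_0.
\end{equation}

Suppose that $C(P)=1+\eta$. Take symmetrized protocols satisfying \eqref{eq:small}.

\emph{Eve's sequence is nearly independent of the protocol.} Since $K^n$ is part of both $X^n$ and $Y^n$, \eqref{eq:small} gives $I(K^n;F)\le\ell$ and $H(K^n|F,L)\le\ell$. Hence $I(K^n,L;Z^n|F)\le2\ell$, and
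\[
\textstyle\sum_iI(K_i;F,Z^i)\le I(K^n;F,Z^n)\le3\ell.
\]
By Pinsker's inequality, for most $i$ the distribution of $(F,Z^i)$ is close to its distribution given $K_i=0$. Under the latter, $Z_i$ is uniform and independent of $(F,Z^{i-1})$. So $H(Z^n|F)=nH(Z)-o(n)$, and
\begin{equation}\label{eq:indep}
I(F,L,K^n;Z^n)=o(n).
\end{equation}

\emph{The posterior approaches the boundary.} Let $k=\lceil\sqrt{\ell n}\,\rceil$. By symmetry and the chain rule,
\[
\sum_{m=0}^{k-1}I(X_n;Y_n|F,L,K^n,X^m,Y^m)\le\ell.
\]
So, for some $m<k$, the variable $G=(F,L,K^n,X^m,Y^m)$ satisfies $I(X_n;Y_n|G)\to0$. By \eqref{eq:indep}, symmetry and the independence of the $Z_i$,
\begin{equation}\label{eq:GZ}
(n-m)I(G;Z_n)\le I(G;Z_{m+1}^n)=o(n).
\end{equation}
Thus every limit in law of $P_{X_nY_n|G}$ is almost surely a product distribution, and when $K_n=1$ all tests have mean zero under it.

Under such a distribution, $U$ and $V$ cannot both have full support. Otherwise, by the last three tests, each $v$ would occur with $E=1$ and with some last entry $y_v$. Each $u$ would occur with some value $x_u$ of $M$. Then $f(u,v)=x_u\oplus y_v$ for all $u,v$, which is false. Therefore
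\begin{equation}\label{eq:bdry}
\E\big[K_n\,\omega(P_{U_nV_n|G})\big]\to0.
\end{equation}

\emph{Reduction to independent inputs.} Let $\Gamma_i=(X_i,Y_i)$ if $E_i=1$, and let $\Gamma_i$ be blank otherwise. Its entropy is $\xi=H(E)+\eta\log36$. Put $G'=(G,\Gamma^n)$. As in \eqref{eq:GZ}, $I(G';Z_n)\le\xi+o(1)$. Since $\omega$ is concave, \eqref{eq:bdry} also holds for $G'$.

The event $\mathcal A=\{K_n=1,E_n=0\}$ has probability at least $1/4$. Fix any value of $(F_0,K^n,\Gamma^n,X^m,Y^m)$ in $\mathcal A$. Then $X^n$ and $Y^n$ are independent, and $U_n$ and $V_n$ are uniform. So $(F,L)$ is a conversation on $(U_n,V_n)$, with $L$ as a last message of Alice and the other variables as private randomness. Hence \eqref{eq:stuck} applies to $P_{U_nV_n|G'}$ given $\mathcal A$.

On $\mathcal A$, the total variation distance from $P_{Z_n|G'}$ to the uniform distribution is at least $\|\gamma\|_1/14$. Pinsker's inequality gives $c_0\le56\sqrt\xi$ in the limit. This is false for small $\eta$, so for such $\eta$ we have $C(P)<1+\eta$. With \eqref{eq:product}, this proves non-additivity.

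\subsection{The Gohari--Anantharam bound}
Any $J$ for $P$, taken independent of $(X',Y')$, can be used for $P\otimes P'$. The first term of the bound grows by $I(X';Y')$. The term $\Theta(J)$ does not change, because $(X',Y')-(X,Y)-(J,Z)$ is a Markov chain. So
\[
C(P\otimes P')\le C_{\rm GA}(P)+C(P').
\]
By \eqref{eq:product}, $C_{\rm GA}(P)\ge1+\eta>C(P)$. \hfill\IEEEQED

\appendix

\subsection{Proof of Lemma \ref{lem:coord}}
For (i), expand $I(A,F_j;B|F_{<j},\Pi)$ in two ways. This shows that conditioning on $F_j$ increases $I(A;B|F_{<j},\Pi)$ by
\[
I(F_j;B|A,F_{<j},\Pi)-I(F_j;B|F_{<j},\Pi).
\]
Use this for odd $j$, exchange $A$ and $B$ for even $j$, and sum.

For (ii), let Alice use the kernels $P_{F_j|AF_{<j}\Pi}$ and Bob the kernels $P_{F_j|BF_{<j}\Pi}$. By Bayes' rule,
\[
\frac{P_{F\Pi}P_{A|F\Pi}P_{B|F\Pi}}{\bar P}
=\prod_{j\text{ odd}}\frac{P_{F_j|BF_{<j}\Pi}}{P_{F_j|F_{<j}\Pi}}
\prod_{j\text{ even}}\frac{P_{F_j|AF_{<j}\Pi}}{P_{F_j|F_{<j}\Pi}}.
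\]
Each factor involves only one of $A$ and $B$. So the expected logarithm can be computed under $P$, where it equals $\Lambda(A,B|\Pi)$.

\subsection{Proof of Lemma \ref{lem:cert}}
Fix $\varepsilon>0$ and put
\[
\Psi_1=\Psi+\varepsilon(\|a\|^2+\|b\|^2)+\lambda\|\gamma\|^2,
\]
with Euclidean norms. Its second derivative in a unit direction $(x,0)$ of $\mathcal H$ is
\[
\partial_x^2\Psi(a,b)+2\varepsilon+2\lambda\|\gamma(x,b)\|^2.
\]
The first term vanishes when $\gamma(a,b)=\gamma(x,b)=0$. By compactness, there is $\rho>0$ such that it is at least $-2\varepsilon$ on $\mathcal S$ whenever $\|\gamma(a,b)\|$ and $\|\gamma(x,b)\|$ are at most $\rho$. For large $\lambda$, the whole expression is therefore nonnegative on $\mathcal S\cap\{\|\gamma\|\le\rho\}$, for all $x$. The same holds for Bob's directions.

Take $\lambda'>\max_{\mathcal S}|\Psi_1|$ and put
\[
\Psi_2=\max\{\Psi_1,\ 2\lambda'\|\gamma\|/\rho-\lambda'\}.
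\]
The second function is separately convex, and it is strictly the larger one where $\|\gamma\|\ge\rho$. So $\Psi_2$ is locally convex, hence convex, along every axis line within $\mathcal S$. Also $\Psi_2\ge\Psi$ on $\mathcal S$, and $\Psi_2\le\Psi+2\varepsilon$ on $\mathcal T$. By \eqref{eq:jensen} and continuity, $\Psi(\mu,\nu)\le\max_{\mathcal T}\Psi+2\varepsilon$.

\subsection{Proof of Lemma \ref{lem:smooth}}
\emph{A pair in $\mathcal N$ is atomic if and only if some $w_e\ne0$.} An atomic pair has at least one atom, which gives one direction. Conversely, let $w_e\ne0$ and fix $j$. For $i=0,1,2$, define
\[
a^{(i)}[g]=a[s_j^ig],\qquad b^{(i)}[h]=b[t_j^ih]
\]
on polynomials of degree at most $D-2$ in the $j$th variable. Since $w_e\neq0$ and $D\ge3$, both $a^{(0)}$ and $b^{(0)}$ are nonzero. Equation \eqref{eq:n1} reads
\[
(a^{(2)}-a^{(1)})\otimes b^{(0)}-2a^{(1)}\otimes b^{(1)}+a^{(0)}\otimes(b^{(2)}+b^{(1)})=0.
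\]
Its $3\times3$ coefficient matrix is invertible. By Sylvester's inequality, the ranks of the two triples sum to at most three, so one triple has rank one.

Suppose it is Bob's, the other case being symmetric. Then $b^{(1)}=\lambda b^{(0)}$ and $b^{(2)}=\lambda'b^{(0)}$. The first relation gives $b[t_j^ih]=\lambda^ib[h]$ for $i\le D-1$ and all $h$ free of $t_j$. Some such $b[h]$ is nonzero, so the case $i=2$ gives $\lambda'=\lambda^2$. The second relation then extends the formula to $i=D$. Thus $b$ annihilates all multiples of $t_j-\lambda$ in $\mathcal P$. By \eqref{eq:n1}, $a$ annihilates all multiples of $(s_j-\lambda)(s_j-\lambda-1)$.

Doing this for every $j$ and dividing successively by these polynomials, we see that $a$ and $b$ are combinations of evaluations on two grids whose differences lie in $\{0,1\}^d$. So the pair is atomic.

\emph{Affinity.} Let $\Psi_0$ be the function prescribed on $\mathcal N$. Let $(a,b)$ be atomic, let $(a',b)\in\mathcal N$, and let $t$ be an atom of $b$. In \eqref{eq:n1}, take a multilinear $h$ that equals $1$ at $t$ and $0$ at the other atoms of $b$. This shows that $a'$ is a combination of evaluations on $t+\{0,1\}^d$, with coefficients linear in $a'$. By uniqueness of the representation, this holds for all atoms $t$ at once, so $(a',b)$ is atomic. The same is true with the roles exchanged.

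Hence an axis line in $\mathcal N$ is either entirely atomic, in which case $\Psi_0$ is affine on it, or contains no atomic pair, in which case $\Psi_0$ vanishes on it.

\emph{Smooth extension.} The set $\mathcal N$ is closed. By a partition of unity, it is enough to extend $\Psi_0$ near each of its points.

Near an atomic pair, choose $e$ with $w_e\ne0$, and define a smooth map $z$ by $z_i=(a\otimes b)[t_i\chi_e]/w_e$. At nearby points of $\mathcal N$, $z$ is an atom of $b$. So all atoms of $a\otimes b$ lie in the grid
\begin{equation}\label{eq:grid}
(z+\{0,1\}^d)\times(z+\{-1,0,1\}^d).
\end{equation}
Let $\psi_z$ be the Lagrange interpolant of $\psi$ on this grid. Its coefficients are smooth in $z$, and $(a\otimes b)[\psi_z]$ is the required extension.

Near a non-atomic pair, $\Psi_0$ vanishes identically. Indeed, consider a convergent sequence of pairs with $\Psi_0\ne0$. Each has an atom $(s,z)$ in the support of $\psi$, so along a subsequence the grids \eqref{eq:grid} converge. The coefficients $\alpha_s$ and $\beta_t$ are the values of $a$ and $b$ on the Lagrange basis polynomials of these grids, so they converge too. The limit is therefore atomic.

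\end{document}
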